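\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbf R}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\vol}{\operatorname{vol}}

\title{Finiteness of three-manifold quotients of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finitely presented groups map onto only finitely many fundamental groups of closed orientable aspherical $3$--manifolds, answering a question of Y.~Liu. Apart from Seifert fibered and $\Sol$ targets, infinitely many quotients can only be caused by Dehn surgery. In particular, a finitely generated group with no infinite cyclic or infinite dihedral quotient has only finitely many orientable $3$--manifold quotients. Vanishing of the first Betti number is not enough. Liu's finiteness theorem for maps of nonzero degree is a special case of the main result.
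\end{abstract}

\maketitle

\section{Introduction}

All $3$--manifolds in this paper are connected and orientable. A group is \emph{tiny} if, up to isomorphism, only finitely many of its quotients are fundamental groups of closed aspherical $3$--manifolds. Allowing nonempty boundary gives the same notion, by Lemma \ref{boundary}.

Dehn surgery produces groups that are not tiny. Let $\gamma$ be a homotopically nontrivial knot in a closed aspherical $3$--manifold $N$. The group of its exterior maps onto the group of every surgery on $\gamma$. After a root of the meridian is adjoined, this remains true for an arithmetic progression of surgeries. If $\gamma$ is a fiber of a Seifert fibered region of $N$, one can even make the root central in that region, up to sign. We call the resulting groups \emph{Dehn extensions} of $\pi_1N$, and define them precisely in Section \ref{Sec-Dehn}. A homomorphism $G\to\pi_1N$ is \emph{flexible} if it lifts to a Dehn extension, and \emph{rigid} otherwise.

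Our main result is the following.

\begin{theorem}\label{main-rigid}
Let $G$ be a finitely presented group. Among the closed aspherical $3$--manifolds $N$ that are neither Seifert fibered nor $\Sol$--geometric, only finitely many admit a rigid homomorphism $G\to\pi_1N$.
\end{theorem}

In \cite[Question 7.1]{Liu}, Y.~Liu asked:

\begin{question}\label{tinyQuestion}
Which groups are tiny?
\end{question}

To state the answer we need some notation for the targets excluded from Theorem \ref{main-rigid}. If $N$ is Seifert fibered, let $w\colon\pi_1N\to\{\pm1\}$ be the action on the fiber subgroup. If $N$ is $\Sol$--geometric, let $\Lambda\cong\ZZ^2$ be the maximal abelian normal subgroup of $\pi_1N$. The quotient $\Omega=\pi_1N/\Lambda$ is infinite cyclic or infinite dihedral, and we let $u$ generate its maximal infinite cyclic subgroup.

\begin{theorem}\label{main-tiny}
A finitely presented group $G$ fails to be tiny if and only if there are a closed aspherical non-Euclidean $3$--manifold $N$ and an epimorphism $\rho\colon G\to\pi_1N$ with one of the following properties.
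\begin{enumerate}
\item The epimorphism $\rho$ is flexible.
\item The manifold $N$ is Seifert fibered with nonzero Euler number, and
$$\dim H^1(G;\QQ^w)>\dim H^1(N;\QQ^w).$$
\item The manifold $N$ is $\Sol$--geometric, and the induced map
$$H_1(\ker(G\to\Omega);\QQ)\to\Lambda\otimes\QQ$$
vanishes on the $\QQ[u^{\pm1}]$--torsion submodule.
\end{enumerate}
\end{theorem}

Thus the existence of infinitely many quotients is always detected by a single epimorphism. We derive two corollaries.

\begin{corollary}\label{main-dihedral}
Let $G$ be a finitely generated group that maps onto neither $\ZZ$ nor the infinite dihedral group. Then only finitely many quotients of $G$, up to isomorphism, are fundamental groups of compact $3$--manifolds.
\end{corollary}

This applies to finitely generated perfect groups and to groups with Serre's property FA. For instance, an integral homology sphere admits $\pi_1$--surjective maps to only finitely many closed $3$--manifolds, with no assumption on the degree. After posing Question \ref{tinyQuestion}, Liu remarks that virtually solvable groups are tiny, and suggests that finitely generated groups with $b_1=0$ are tiny as well. Both statements need correction: Example \ref{examples} gives a virtually nilpotent group with $b_1=0$ that is not tiny. So the dihedral group cannot be omitted from Corollary \ref{main-dihedral}.

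\begin{corollary}[Soma \cite{So}, Liu \cite{Liu}]\label{main-degree}
A closed $3$--manifold admits maps of nonzero degree to only finitely many closed aspherical $3$--manifolds that are neither Seifert fibered nor $\Sol$--geometric.
\end{corollary}

The second corollary is not new. It is the special case of Theorem \ref{main-rigid} in which rigidity comes from the fundamental class. For the history of domination, see \cite{BBW,BRW,Liu,WZ}. Without a degree assumption, earlier finiteness results concern restricted targets. Reid, Wang and Zhou \cite{RWZ} treated non-Haken hyperbolic sources and hyperbolic targets. Agol and Liu \cite{AL} proved Simon's conjecture on knot groups, introducing Dehn extensions along solid tori for that purpose. Liu \cite{LiuJT} used these to describe homomorphisms to Kleinian groups of bounded covolume. For arbitrary $3$--manifold targets, Groves, Hull and Liang \cite{GHL} showed that every finitely generated group is a quotient of a finitely presented group with the same homomorphisms. We do not use their theorem, but it reduces Question \ref{tinyQuestion} for finitely generated groups to the case settled here.

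The proof of Theorem \ref{main-rigid} follows the area method of Cooper \cite{Co}, Agol--Liu \cite{AL} and Liu \cite{Liu}. A presentation complex of $G$ can be mapped into $N$ with bounded hyperbolic area. If $N$ is complicated, it contains a Seifert fibered region whose fiber is too expensive to cross homologically. In \cite{Liu} this contradicts Poincar\'e duality, and no factorization is constructed. We show that in every case it produces an actual lift to a Dehn extension. For this the regions must be allowed to be immersed and to have nonorientable base, and nonorientable bases account for the dihedral group above. The lift can then be pushed to infinitely many surgeries, which gives the converse needed in Theorem \ref{main-tiny}.

Section \ref{Sec-background} collects facts about geometric decompositions. Section \ref{Sec-Dehn} constructs Dehn extensions, and Section \ref{Sec-finiteness} proves Theorem \ref{main-rigid}. Section \ref{Sec-rigidity} gives two criteria for rigidity. Section \ref{Sec-geometric} treats Seifert fibered and $\Sol$ targets. Section \ref{Sec-tiny} proves Theorem \ref{main-tiny} and Corollary \ref{main-dihedral}, and Section \ref{Sec-conclusion} lists some remaining questions.

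\section{Background}\label{Sec-background}

In this section, we fix notation for geometric decompositions and describe two numerical invariants of gluings. We use \cite{AFW,Th} for standard facts. In particular, closed aspherical $3$--manifolds are determined by their fundamental groups, and these groups are residually finite.

\subsection{Geometric pieces}
Let $N$ be a compact irreducible $3$--manifold with empty or toral boundary, and suppose that $\pi_1N$ is not virtually solvable. Among closed aspherical manifolds this excludes the Euclidean, $\Nil$ and $\Sol$ ones. Among manifolds with boundary it excludes the solid torus and the interval bundles over the torus and the Klein bottle.

The geometric decomposition cuts $N$ along disjoint tori and Klein bottles, the \emph{cutting surfaces}. Each piece $J$ is hyperbolic or is Seifert fibered over a hyperbolic $2$--orbifold, and fibers never match across a cutting surface. These properties characterize the decomposition, which lifts to finite covers. A closed $N$ is \emph{non-geometric} if it has a cutting surface. We write $B_J$ for the complete finite-volume hyperbolic structure on the interior of $J$, or on its base orbifold, respectively.

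\begin{lemma}\label{covers}
A non-geometric manifold has a cover of degree at most two in which all cutting surfaces are tori and all Seifert pieces have orientable base. In a further cover of degree at most two, no piece is adjacent to itself.
\end{lemma}

\begin{proof}
Consider the orientation characters of the base orbifolds and of the cutting Klein bottles. They vanish on the boundary tori of the pieces, so they fit together into a class in $H^1(N;\ZZ/2)$. This class defines the first cover. For the second, use the class dual to the union of the tori that have the same piece on both sides.
\end{proof}

The next statement is Thurston's Dehn surgery theorem applied to the hyperbolic pieces, together with its elementary Seifert fibered analogue.

\begin{lemma}\label{fillings}
Let $X$ be compact and irreducible with nonempty toral boundary, and suppose $\pi_1X$ is not virtually solvable. On each boundary torus choose a sequence of distinct slopes. If the torus belongs to a Seifert piece, require their intersection numbers with the fiber to tend to infinity. Then all but finitely many of the resulting closed manifolds are aspherical and inherit their geometric decomposition from $X$. Each core curve becomes a geodesic whose length tends to zero, or a singular fiber whose order tends to infinity.
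\end{lemma}

\subsection{Invariants of gluings}
Let $N$ be non-geometric and oriented. As in \cite[Section 3]{Liu}, a boundary torus $T$ of a piece carries a quadratic form $q$ on $H_1(T;\RR)$. For a hyperbolic piece, $q$ is the squared length in the cusp cross-section, scaled to have systole one. For a Seifert piece with fiber $h$, it is $q(\alpha)=(\alpha\cdot h)^2$. On integral classes, every nonzero value of $q$ is at least one.

A cutting surface $S$ has a neighborhood $U_S$ that is either $T\times[-1,1]$ or its quotient by a free involution $(x,r)\mapsto(\sigma x,-r)$. We take $T$ to be flat, $\sigma$ to be affine, and the fibers of adjacent pieces to be straight. The two ends of $T\times[-1,1]$ give forms $q_+$ and $q_-$ on $H_1(T;\RR)$. Put
$$\Delta(S)=\det(q_++q_-),$$
computed in an integral basis. This number is positive because fibers do not match. It is the fourth power of Liu's edge distortion.

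Let $J$ be a Seifert piece. Let $J'$ be $J$ if the base is orientable, and otherwise the double cover in which the fibers can be oriented. On each boundary torus $T_\delta$ of $J'$, let $q_\delta$ be the form coming from the other side of the cutting surface. Then $q_\delta(h)\geq1$. Let $\nu_\delta\in H_1(T_\delta;\RR)$ be the class that is $q_\delta$--orthogonal to $h$ and satisfies $\nu_\delta\cdot h=1$. Since $J'$ contains a horizontal surface, there is a unique real number $e(J)$ with
\begin{equation}\label{charge}
\sum_\delta\nu_\delta=e(J)\,h\qquad\text{in }H_1(J';\RR).
\end{equation}
The collections of numbers $\Delta(S)$ and $|e(J)|$ are topological invariants of $N$.

\begin{lemma}\label{twists}
Change a gluing of $N$ by the $j$th power of a Dehn twist along a slope $z$.
\begin{enumerate}
\item Suppose $z$ is the fiber of a Seifert piece $J$. Then the result is a surgery on a regular fiber and does not depend on which boundary torus of $J$ is used. With a suitable sign convention, $e(J)$ changes by $j$ or $2j$, according as the base is orientable or not. The other pieces keep their values of $e$.
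\item Suppose $q_+(z)q_-(z)>0$, and $\sigma z=\pm z$ if $S$ is a Klein bottle. Then $\Delta(S)\to\infty$ as $|j|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the twist replaces $\nu_\delta$ by $\nu_\delta+jh$ on each lift of the torus. It fixes $h$, which determines the corresponding class on the other side if that side is Seifert fibered.

In (2), use a basis beginning with $z$ and write $q_\pm=a_\pm(x+b_\pm y)^2+c_\pm y^2$. Then
$$\Delta(S)=(a_++a_-)(c_++c_-)+a_+a_-(b_+-b_-)^2.$$
The twist changes $b_+-b_-$ by $\pm j$ for a torus, and by $\pm2j$ for a Klein bottle.
\end{proof}

The following is a variant of \cite[Proposition 4.1]{Liu}.

\begin{lemma}\label{finiteGluings}
Fix a finite collection of pieces and a constant $C$. Only finitely many non-geometric manifolds have at most $C$ pieces, all from the collection, and satisfy $\Delta(S)\leq C$ and $|e(J)|\leq C$ for all $S$ and $J$.
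\end{lemma}

\begin{proof}
We may fix the pieces and the pattern in which their boundaries are paired. We claim that each gluing is determined up to finitely many choices and twists along fibers.

Suppose $S$ is a torus. If both forms are definite, then $q_-\leq(C/\det q_+)q_+$, which leaves finitely many gluings. If $q_-=(\,\cdot\;h_-)^2$, then $\Delta(S)=\det q_++q_+(h_-)$. So $h_-$ has finitely many positions on the other side, up to twisting along the fiber of that side if it has one. The position of $h_-$ determines the gluing up to twisting along $h_-$.

If $S$ is a Klein bottle, the gluing is determined by an integral basis $z_1,z_2$ of eigenvectors of $\sigma$, and $\Delta(S)=4q_+(z_1)q_+(z_2)$. Both values of $q_+$ are therefore bounded, and the claim follows again.

By Lemma \ref{twists}(1), only the total twisting at each Seifert piece matters. The bound on $e(J)$ bounds this total.
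\end{proof}

\section{Dehn extensions}\label{Sec-Dehn}

In this section, we construct Dehn extensions, map them onto surgeries, and give a cohomological condition for lifting to them. Throughout, $N$ is closed and aspherical.

\subsection{Fibered regions}

\begin{definition}\label{region}
A \emph{fibered region} of $N$ is a Seifert fibered manifold $W$ with an immersion $\iota\colon W\to N$ of one of the following types. The last two occur only for non-geometric $N$.
\begin{enumerate}[(i)]
\item $W$ is a tubular neighborhood of a homotopically nontrivial knot, with a product fibration.
\item $W=U_S$ for a cutting surface $S$, with a Seifert fibration by straight circles.
\item $W$ is a Seifert piece $J$ with a collar $T\times[-1,1]$ attached to each boundary torus. Each collar maps onto the adjacent $U_S$ by the identity or the double covering, and is fibered by parallel straight circles.
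\end{enumerate}
\end{definition}

The map $\iota$ is injective, except that in type (iii) it is two-to-one over $U_S$ when $S$ is a Klein bottle or has $J$ on both sides.

Let $w\colon\pi_1W\to\{\pm1\}$ record the orientation of the fibers. The bundle of groups $\RR/\ZZ$ twisted by $w$ acts on $W$ by rotating the fibers. Let
$$\theta\in H^2(W,\partial W;\ZZ^w)$$
be Poincar\'e dual to a regular fiber. If $w$ is trivial, then $\theta$ is rationally nonzero, because $W$ has nonempty boundary.

Choose a fibered neighborhood $V=D^2\times S^1$ of a regular fiber, in the interior of the part of $W$ on which $\iota$ is injective. Use coordinates $(\alpha,\beta)\in(\RR/\ZZ)^2$ on $\partial V$, with $\beta$ along the fiber. Put $X=N\setminus\operatorname{int}V$. Let $N(j)$ be obtained by gluing $(\alpha,\beta)\in\partial V$ to $(\alpha,\beta+j\alpha)\in\partial X$.

\subsection{The construction}
Fix an integer $m\geq1$. Take the twisted bundle of groups $\RR/\ZZ$ over $V$ and over $W\setminus\operatorname{int}V$. Glue them along $\partial V$, identifying the coordinate $s$ on the inside with $s+m\alpha$ on the outside. The result is a circle bundle $E\to W$ with a zero section over $W\setminus\operatorname{int}V$. Its Euler class relative to $\partial W$ is $\pm m\theta$.

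If $\iota$ is injective, define
$$\hat N=(N\setminus\operatorname{int}W)\cup_{\partial W}E,$$
where $\partial W$ is attached to $E$ along the zero section.

In general, cut $N$ along $\iota(\partial W)$ into blocks. Over each block, $W$ is a covering with at most two sheets. Replace the block by the bundle whose fiber over $x$ is the product of the circles $E_y$, for the points $y$ of these sheets above $x$. Along a torus between two blocks, glue the subbundles on which the coordinates of all sheets ending at that torus are zero. Call the resulting space $\hat N$. It has a natural projection $p_0\colon\hat N\to N$.

\begin{definition}\label{extension}
The group $\pi_1\hat N$, with the map $p_{0*}\colon\pi_1\hat N\to\pi_1N$, is the \emph{Dehn extension} along $W$ with denominator $m$. A homomorphism $G\to\pi_1N$ is \emph{flexible} if it lifts to $\pi_1\hat N$ for some $W$ and $m$.
\end{definition}

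In type (i), $E$ is homotopy equivalent to a torus. Then $\pi_1\hat N$ is obtained from $\pi_1X$ by adjoining to the peripheral subgroup an $m$th root of the meridian. This is the extension of \cite{AL}, and it does not depend on the choice of product fibration.

\begin{lemma}\label{surgeryMaps}
For every integer $k$ there is a $\pi_1$--surjective map $p_k\colon\hat N\to N(mk)$. If $\kappa\colon\pi_1N\to Q$ is a homomorphism to a finite group whose order divides $k$, then there is a homomorphism $\kappa_k\colon\pi_1N(mk)\to Q$ with $\kappa_kp_{k*}=\kappa p_{0*}$.
\end{lemma}

\begin{proof}
A point of $\hat N$ is a point $x$ of a block together with a coordinate $s_y$ for each sheet above $x$. Define $p_k$ by moving $x$ along the fibers of each sheet by $ks_y$. Where there are two sheets, the two motions are translations of a flat torus and commute. The definitions agree along the tori between blocks, since the coordinates of the ending sheets vanish there. On $\partial V$, the inside formula gives $(\alpha,\beta+ks)$ and the outside formula gives $(\alpha,\beta+ks+mk\alpha)$. These are the same point of $N(mk)$. The zero sections embed $X$ in $\hat N$, and $p_k$ is the identity on $X$. Hence $p_{k*}$ is onto.

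Let $h$ be a fiber on $\partial V$. Since $\kappa(h)^k=1$, the restriction of $\kappa$ to $\pi_1X$ kills the new meridian, and so induces $\kappa_k$. By van Kampen's theorem, the kernel of $p_{0*}$ is normally generated by the circle fibers of $E$. The map $p_k$ sends these to conjugates of $h^{\pm k}$, so both $\kappa_kp_{k*}$ and $\kappa p_{0*}$ factor through $\pi_1N$. They agree on $\pi_1X$, which maps onto $\pi_1N$.
\end{proof}

\subsection{Lifting}
For a map $f\colon K\to N$ and an immersion $\iota\colon W\to N$, put
$$K_W=\{(x,y)\in K\times W: f(x)=\iota(y)\}.$$
Let $K_{\partial W}$ be the subset where $y\in\partial W$. We also write $f$ for the projection $K_W\to W$.

\begin{lemma}\label{lifting}
Let $W$ be a fibered region, and suppose $(K_W,K_{\partial W})$ is a finite CW pair. If $f^*\theta=0$ in $H^2(K_W,K_{\partial W};\QQ^w)$, then $f_*\colon\pi_1K\to\pi_1N$ is flexible. It suffices to verify the vanishing after replacing $W$ by a finite cover.
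\end{lemma}

\begin{proof}
Choose $m\geq1$ with $mf^*\theta=0$ integrally. Then $f^*E$ has a section over $K_W$ that is zero over $K_{\partial W}$. Its values are the coordinates of a lift $K\to\hat N$. The last assertion follows by transfer.
\end{proof}

\begin{lemma}\label{flexibleCovers}
Let $\rho\colon G\to\pi_1N$ be flexible, and let $N'\to N$ be a finite cover. Then the restriction $\rho^{-1}(\pi_1N')\to\pi_1N'$ is flexible.
\end{lemma}

\begin{proof}
A component $W'$ of $W\times_NN'$ is a fibered region of $N'$. The class $\theta$ pulls back to $d\theta'$, where $d\geq1$ is the number of fibers above a regular fiber. So $E$ pulls back to the bundle for $W'$ with denominator $md$, relative to the boundary. Forgetting the coordinates that do not belong to $W'$ gives a map $\hat N\times_NN'\to\hat N'$ over $N'$. Compose the given lift with this map.
\end{proof}

\section{Finiteness of rigid targets}\label{Sec-finiteness}

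In this section, we prove Theorem \ref{main-rigid}. Fix a finite simplicial $2$--complex $K$ with $\pi_1K=G$ and with $t\geq1$ triangles.

\begin{proposition}\label{bounds}
There is a constant $C=C(t)$ with the following property. Let $N$ be closed and aspherical, with $\pi_1N$ not virtually solvable, and let $\rho\colon G\to\pi_1N$ be rigid. Then:
\begin{enumerate}
\item $\sum_J\vol(B_J)\leq\pi t$, where volume means area in dimension two.
\item Closed geodesics in hyperbolic pieces have length at least $1/C$, and cone points of Seifert pieces have order at most $C$.
\item $\Delta(S)\leq C$ for every cutting surface $S$.
\item If $N$ is non-geometric, then $|e(J)|\leq C$ for every Seifert piece $J$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of the section.

\subsection{Straight maps}
By the Margulis lemma, there is a universal constant $\ell>0$ such that the cusp neighborhoods of $B_J$ whose boundary has systole at most $\ell$ are embedded and disjoint. Choose cusp neighborhoods with boundary systole between $\ell/2$ and $\ell$. Write their metrics as $dr^2+e^{-2r}g$, with $r\geq0$.

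For $R\geq1$, let $J^R$ be the part of $J$ lying over the complement of the regions $r>R$. The part lying over $0\leq r\leq R$ in one cusp is a \emph{shell}. We assemble $N$ from the manifolds $J^R$ and thin neighborhoods of the cutting surfaces. We take $U_S$ to be the union of the thin neighborhood of $S$ and the adjacent shells.

In the universal cover $\tilde N$, call the components over the $J^R$ \emph{chambers}, and those over the thin neighborhoods \emph{walls}. They are contractible, and their adjacency graph is a tree. A chamber projects to $\HH^3$ or $\HH^2$ with a family of horoballs removed, and the fibers of this projection are points or lines. Its adjacent walls correspond to the centers of the horoballs.

Suppose first that $N$ is non-geometric. We build a $\rho$--equivariant map $\tilde K\to\tilde N$, one orbit of cells at a time.

Send each vertex into a wall. An edge then determines a segment in the tree. Each chamber on this segment is entered and left through distinct walls, which determine a complete geodesic in hyperbolic space. Send a subinterval of the edge to a lift of this geodesic, truncated at depth $R$. Connect these lifts by paths in the walls.

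A triangle determines a possibly degenerate tripod in the tree. Divide the triangle into discs indexed by the vertices of the tripod, in the usual way. A chamber other than the center gives a \emph{band} between two sides, and these two sides follow the same geodesic. Map the band so that its projection collapses it onto that truncated geodesic. If the center is a chamber, it gives a \emph{hexagon}, and the three adjacent walls determine an ideal triangle. Map the hexagon so that it projects diffeomorphically onto the truncated ideal triangle. The boundaries of the remaining discs now lie in walls, and we extend over them inside those walls.

The geodesics and ideal triangles used here form finitely many orbits and do not depend on $R$. We always take $R$ so large that each of them meets the horoballs of depth $R$ only at its own ideal vertices, in disjoint neighborhoods of them. This makes the construction possible.

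If $N$ is geometric, send the vertices to generic points, and map each simplex so that it projects to a geodesic simplex. In this case we count each whole triangle as a hexagon.

We call the resulting map $f\colon K\to N$ \emph{straight}. Pull back hyperbolic area to the hexagons, and give the rest of $K$ area zero. Each triangle has at most one hexagon, so the total area is at most $\pi t$.

\subsection{Cycles of bounded area}
We apply $f$ to the following immersed manifolds $W$, called \emph{test regions}.
\begin{enumerate}[(a)]
\item The part of $J$ over an embedded metric neighborhood of a closed geodesic, if $J$ is hyperbolic, or of a cone point, if $J$ is Seifert fibered. We take $R$ so large that $W\subset J^R$.
\item The manifold $T\times[-1,1]$ covering some $U_S$.
\item A fibered region of type (iii), replaced by its fiber-orientation double cover if $w$ is nontrivial.
\end{enumerate}
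We choose the radii and the cusp neighborhoods generically, so that $f$ is transverse to $\partial W$.

The next two lemmas give a version of the bounded spanning property of \cite[Lemma 3.4]{AL} and \cite[Section 5]{Liu}.

\begin{lemma}\label{matrix}
Let $B$ be a matrix with entries in $\{0,\pm1\}$. Suppose every column has at most three nonzero entries, and at most $n$ columns have three. Then $\ker B$ is spanned by integer vectors with entries of absolute value at most $2^{n+2}$.
\end{lemma}

\begin{proof}
The kernel is spanned by the relations among minimal dependent sets of columns. Consider such a set, of $p$ columns, and discard its zero rows. The rank is $p-1$, so the relation can be written with coefficients that are $(p-1)\times(p-1)$ minors, up to sign.

By minimality, the bipartite graph of nonzero entries is connected. It has at least $2p-1$ vertices and at most $2p+n$ edges, so its first Betti number is at most $n+2$. The nonzero terms of a minor are perfect matchings of a subgraph, and any two such matchings differ by a cycle modulo two. Hence there are at most $2^{n+2}$ terms.
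\end{proof}

\begin{lemma}\label{spanning}
Let $f$ be straight and $W$ a test region. Then $(K_W,K_{\partial W})$ is a finite CW pair, and $H_2(K_W,K_{\partial W};\QQ)$ is spanned by integral cycles of area at most
$$A=2^{4t+4}\pi t.$$
\end{lemma}

\begin{proof}
The universal cover of $W$ lifts to embedded copies $\tilde W\subset\tilde N$. We claim that the preimage of a copy $\tilde W$ in a triangle of $\tilde K$ is either empty or a disc meeting each side in at most one interval.

In case (a), this follows from convexity of the metric neighborhood. In cases (b) and (c), $\tilde W$ corresponds to a subtree, namely one wall, or one chamber with all its walls. Up to the choice of collars, it is the union of these parts and one horoball shell in each chamber adjacent to the subtree. A tripod disjoint from the subtree contains at most one such chamber, and the claim follows from convexity of horoballs. If the tripod meets the subtree, it does so in a connected set. The corresponding discs of the triangle form a single disc. To it we attach, along disjoint arcs, the convex parts cut from neighboring bands or hexagons by the horoballs. The result is again a disc. The same argument, applied to a segment instead of a tripod, shows that each side meets it in at most one interval.

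These discs are the $2$--cells of $K_W$, and the intervals are the $1$--cells not contained in $K_{\partial W}$. Thus $H_2(K_W,K_{\partial W};\QQ)$ is the kernel of a matrix as in Lemma \ref{matrix}.

The copies $\tilde W$, counted with multiplicity, fall into at most four families of pairwise disjoint copies. In case (c), one factor of two comes from coloring adjacent chambers differently, and the other from the double cover. A triangle cannot contain two disjoint discs that both meet all three sides. So at most $4t$ columns have three nonzero entries. Also, $K_W$ has area at most $4\pi t$. Lemma \ref{matrix} now gives the bound.
\end{proof}

\begin{lemma}\label{shell}
Let $c$ be an integral relative cycle of area at most $A$ in a test region of type (b) or (c). Suppose $c$ crosses the tori of a shell in the class $\alpha$. Then the form $q$ of that shell satisfies $q(\alpha)\leq L^2$, where $L=4A/\ell$.
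\end{lemma}

\begin{proof}
Let $\xi$ be a parallel unit $1$--form on the cusp cross-section $r=0$ of $B_J$, pulled back to the shell. The $2$--form $e^{-r}dr\wedge\xi$ has norm one. By Stokes' theorem, its integral over the part of $c$ in the shell is $\pm(1-e^{-R})\xi(\alpha)$. Hence $|\xi(\alpha)|\leq2A$. For a suitable $\xi$ we have $|\xi(\alpha)|\geq(\ell/2)\sqrt{q(\alpha)}$.
\end{proof}

\subsection{The bounds}

\begin{proof}[Proof of Proposition \ref{bounds}]
Since $\rho$ is rigid, Lemma \ref{lifting} shows that $f^*\theta$ is rationally nonzero for every straight map $f$ and every fibered region to which the lemma applies. In particular, no straight map misses a homotopically nontrivial knot.

(1) Let $Z_J\subset B_J$ be the union of the projections of the geodesics and triangles used in $J$. Let $t_J$ be the number of these triangles, so that $\sum t_J\leq t$.

Suppose $J$ is Seifert fibered and $\vol(B_J)>\pi t_J$. Then some regular point of $B_J$ lies outside $Z_J$. For large $R$ the fiber over this point misses $f(K)$, which is impossible.

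Suppose $J$ is hyperbolic. For the same reason, every loop in $B_J\setminus Z_J$ is null-homotopic in $B_J$. So each component of $B_J\setminus Z_J$ lifts isometrically to $\HH^3$. Pulling back the gradient of a Busemann function gives a unit vector field on $B_J\setminus Z_J$ with divergence two. Apply the divergence theorem after removing deep cusp neighborhoods and thin neighborhoods of the geodesics, whose boundary areas can be made arbitrarily small. Each triangle contributes two sides, so $2\vol(B_J)\leq2\pi t_J$. This is Cooper's argument \cite{Co}.

(2) Fix $r$ with $2\pi(\cosh r-1)>A$. By the Margulis lemma, every sufficiently short closed geodesic has an embedded neighborhood of radius greater than $r$, and so does every cone point of sufficiently large order. The thresholds depend only on $r$. Suppose such a neighborhood exists, and let $W$ be the corresponding test region, with $r$ increased slightly if necessary for transversality. It is also a fibered region of type (i).

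In polar coordinates about the geodesic or the cone point, consider the form
$$\omega=\frac{\sinh s\;ds\wedge d\varphi}{2\pi(\cosh r-1)}.$$
It defines a closed form on $W$ that restricts to zero on $\partial W$ and has integral $\pm1$ over a meridian disc. So it represents $\pm\theta$. Its integral over each cycle from Lemma \ref{spanning} is an integer of absolute value less than one. Hence $f^*\theta=0$ rationally, a contradiction.

(3) Let $W=T\times[-1,1]$ cover $U_S$. Consider the image of
$$H_2(K_W,K_{\partial W};\QQ)\to H_2(W,\partial W;\QQ)\cong H_1(T;\QQ).$$
If $S$ is a Klein bottle, this image is invariant under $\sigma$. Suppose it is a proper subspace. Then it lies in the line spanned by a slope $z$, and we can take $\sigma z=\pm z$ in the Klein bottle case. So $U_S$ has a Seifert fibration with fiber $z$. On $W$, the corresponding class $\theta$ is a multiple of the intersection pairing with $z$, which vanishes on the image. This contradicts Lemma \ref{lifting}.

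Therefore two of the cycles from Lemma \ref{spanning} give independent classes $\alpha,\beta\in H_1(T;\ZZ)$. By Lemma \ref{shell} and Hadamard's inequality,
$$\Delta(S)\leq(q_++q_-)(\alpha)\cdot(q_++q_-)(\beta)\leq4L^4.$$

(4) Let $W$ be the test region of type (c) for $J$. Some cycle $c$ from Lemma \ref{spanning} has intersection number $\lambda\neq0$ with the fiber $h$. Its boundary classes $\alpha_\delta$ all satisfy $\alpha_\delta\cdot h=\lambda$, up to a common sign. Write $\alpha_\delta=\lambda\nu_\delta+y_\delta h$. Each collar of $W$ includes the shell on the far side of the cutting surface, so Lemma \ref{shell} gives
$$y_\delta^2\leq y_\delta^2\,q_\delta(h)\leq q_\delta(\alpha_\delta)\leq L^2.$$
Since $\sum\alpha_\delta=0$ in $H_1(J';\RR)$, equation \eqref{charge} gives $\lambda e(J)=-\sum y_\delta$. Hence $|e(J)|$ is at most $L$ times the number of boundary components of $J'$. That number is bounded by (1).
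\end{proof}

\begin{proof}[Proof of Theorem \ref{main-rigid}]
Volumes of hyperbolic $3$--manifolds and areas of hyperbolic $2$--orbifolds have a positive lower bound. So Proposition \ref{bounds}(1) bounds the number of pieces. By parts (1) and (2) and the J{\o}rgensen--Thurston theorem, only finitely many hyperbolic pieces occur. This settles the case of hyperbolic $N$. The same two parts leave finitely many base orbifolds, hence finitely many Seifert pieces with boundary. For non-geometric $N$, conclude with parts (3) and (4) and Lemma \ref{finiteGluings}.
\end{proof}

There are only finitely many Euclidean $2$--orbifolds, so the proof also gives the following.

\begin{corollary}\label{bases}
The closed aspherical Seifert fibered manifolds that admit a rigid homomorphism from $G$ have only finitely many base orbifolds.
\end{corollary}

\section{Two sources of rigidity}\label{Sec-rigidity}

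In this section, we show that rigidity follows from nonzero degree, and also from the absence of cyclic and dihedral quotients.

Both arguments reduce to the case where $W$ is embedded and $w$ is trivial. In that case put $N^-=N\setminus\operatorname{int}W$, so that $\hat N=N^-\cup E$. The components of $N^-$ are irreducible and have incompressible boundary. Each torus of $\partial W$ is $\pi_1$--injective in $E$; in type (i) this uses $m\neq0$. Hence $\hat N$ is aspherical. The pullback of $E$ to itself has a tautological section, which agrees with the zero section on $\partial W$. Therefore
\begin{equation}\label{vanishing}
p_0^*\theta=0\quad\text{in}\quad H^2(E,\partial W;\QQ)=H^2(\hat N,N^-;\QQ).
\end{equation}

\begin{proposition}\label{degreeRigid}
A map of nonzero degree from a closed $3$--manifold $M$ to a closed aspherical $3$--manifold $N$ induces a rigid homomorphism.
\end{proposition}

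\begin{proof}
Suppose the homomorphism is flexible. By Lemmas \ref{covers} and \ref{flexibleCovers}, we may pass to finite covers and assume that $W$ is embedded and $w$ is trivial. By duality, there is $\xi\in H^1(W;\QQ)$ such that $\xi\smile\theta$ generates $H^3(W,\partial W;\QQ)\cong H^3(N;\QQ)$. By \eqref{vanishing}, $p_0^*$ is zero on $H^3(N;\QQ)$. The given map factors through the aspherical space $\hat N$ up to homotopy, so it has degree zero.
\end{proof}

Corollary \ref{main-degree} follows from Proposition \ref{degreeRigid} and Theorem \ref{main-rigid}.

\begin{proposition}\label{bettiRigid}
Let $G$ be finitely generated, and suppose that every subgroup of index at most two has $b_1=0$. Then every epimorphism $\rho\colon G\to\pi_1N$, with $N$ closed and aspherical, is rigid.
\end{proposition}

\begin{proof}
Suppose $\rho$ is flexible. If $N$ is non-geometric, pass to the first cover of Lemma \ref{covers} and to the corresponding subgroup of $G$. We still have $b_1(G)=0$, and hence $b_1(N)=0$. All tori in $N$ therefore separate, so $W$ is embedded and $w$ is trivial. Let $H\leq\pi_1\hat N$ be the image of a lift of $\rho$. Then $b_1(H)=0$.

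Since $H^2(N;\QQ)=0$, the nonzero class $\theta\in H^2(N,N^-;\QQ)$ is the coboundary of a class $\phi\in H^1(N^-;\QQ)$. This class is nonzero on some component $T$ of $\partial W$. By \eqref{vanishing}, $\phi$ extends over $\hat N$, and $H$ lies in the kernel of the extension.

The torus $T$ divides $N$ into a component $X_0$ of $N^-$ and a manifold $Y\supset W$. Both are irreducible. Correspondingly, $\hat N=X_0\cup_T\hat Y$. The kernel of $\phi$ on $\pi_1T$ is generated by the slope $\lambda$ that is rationally null-homologous in $X_0$. This slope has infinite order in $\pi_1X_0$ by incompressibility. It has infinite order in $H_1(Y)$ because $b_1(N)=0$.

Let $H$ act on the Bass--Serre tree of $\pi_1X_0*_{\pi_1T}\pi_1\hat Y$. Its edge stabilizers are conjugate into $\langle\lambda\rangle$. So $H$ is the fundamental group of a finite graph of groups with cyclic edge groups and finitely generated vertex groups. The graph is a tree, since $b_1(H)=0$.

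Call a vertex \emph{active} if its group has nontrivial image in $\pi_1X_0$ or in $\pi_1Y$, whichever applies. By the compact core theorem \cite{Sc}, such an image is the group of a compact $3$--manifold with a boundary component of positive genus. So an active vertex group has $b_1\geq1$. There is an active vertex, since the vertex groups generate $H$ and $H$ maps onto $\pi_1N$. Both ends of an edge with nontrivial group are active. These edges form a forest, so they are fewer than the active vertices. The Mayer--Vietoris sequence now gives
$$b_1(H)\geq\sum_vb_1(H_v)-\sum_eb_1(H_e)\geq1,$$
a contradiction.
\end{proof}

The final count is the classical argument for local indicability of cyclic amalgams; compare \cite{KS}.

\section{Seifert fibered and $\Sol$ targets}\label{Sec-geometric}

In this section, we treat conditions (2) and (3) of Theorem \ref{main-tiny}. The upper bounds adapt the torsion argument of \cite{WZ} and the Alexander polynomial argument of \cite{BBW}. The group $G$ is finitely presented.

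\begin{proposition}\label{seifert}
Let $\rho\colon G\to\pi_1N$ be an epimorphism, where $N$ is closed, aspherical and Seifert fibered with Euler number $e\neq0$. If condition (2) of Theorem \ref{main-tiny} holds, then $G$ is not tiny. Otherwise $|e|$ is bounded in terms of $G$.
\end{proposition}

\begin{proof}
Let $h$ be the fiber, and let $\Gamma=\pi_1N/\langle h\rangle$ be the group of the base orbifold.

Suppose (2) holds. By the inflation--restriction sequence, there is a cocycle $\psi\colon G\to\ZZ^w$ with $\psi(\ker\rho)=d\ZZ$ for some $d>0$. For $n$ coprime to the cone orders, rotation of the fibers through multiples of $1/n$ has no fixed points. The quotient $N_n$ has the same base and has Euler number $ne$, and $\pi_1N_n$ is obtained from $\pi_1N$ by adjoining $h^{1/n}$. The formula
$$g\mapsto h^{\psi(g)/n}\rho(g)$$
defines a homomorphism $G\to\pi_1N_n$. Its image maps onto $\Gamma$ and contains $h^{d/n}$. So the image is the group of a closed Seifert fibered manifold with the same base and with Euler number at least $n|e|/d$ in absolute value. Letting $n$ grow gives infinitely many quotients.

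Suppose (2) fails. Then $H_1(G;\ZZ^w)\to H_1(N;\ZZ^w)$ is a surjection between groups of equal rank, so it is onto on torsion subgroups. Consider the exact sequence
$$H_2(\Gamma;\ZZ^w)\to\ZZ h\to H_1(N;\ZZ^w).$$
The first map is evaluation of the Euler class. Modulo torsion, its source is generated by a nonzero integer multiple of the fundamental class of the base orbifold. Hence $h$ has finite order at least $|e|$ in $H_1(N;\ZZ^w)$. Thus $|e|$ is at most the order of the torsion subgroup of $H_1(G;\ZZ^w)$. There are only finitely many characters $w$ of $G$.
\end{proof}

For a $\Sol$ manifold, $u$ acts on $\Lambda$ with determinant one. Call its trace the \emph{trace} of $N$; it has absolute value at least three.

Only finitely many $\Sol$ manifolds have a given trace. For torus bundles, this is the finiteness of the number of conjugacy classes in $\mathrm{SL}_2(\ZZ)$ with that trace. Otherwise $N$ is a union of two twisted interval bundles over the Klein bottle. If the gluing matrix in the two eigenbases has rows $(a,b)$ and $(c,d)$, the trace is $2(ad+bc)/(ad-bc)$. As the trace is not $\pm2$, all four entries are nonzero, and therefore bounded.

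\begin{proposition}\label{sol}
Let $\rho\colon G\to\pi_1N$ be an epimorphism, where $N$ is $\Sol$--geometric. If condition (3) of Theorem \ref{main-tiny} holds, then $G$ is not tiny. Otherwise the trace of $N$ is bounded in terms of $G$.
\end{proposition}

\begin{proof}
Put $G_1=\ker(G\to\Omega)$ and $\mathcal A=H_1(G_1;\ZZ)$. This is a finitely generated $\ZZ[\Omega]$--module. Let $n_0$ be the trace of $N$, and let $\phi_{n_0}\colon\mathcal A\to\Lambda$ be the surjection induced by $\rho$.

Suppose (3) fails. Then the eigenvalues of $u$ on $\Lambda$ are roots of the order of the torsion submodule of $\mathcal A\otimes\QQ$. The preimage of $\langle u\rangle$ in $G$ is the group of a simplicial complex with at most $2t$ triangles, where $t$ is as in Section \ref{Sec-finiteness}. The order divides a nonzero minor of the second boundary matrix of its infinite cyclic cover. Each column of that matrix has three nonzero entries, all of the form $\pm u^i$. So the minor is an integer Laurent polynomial whose coefficients have absolute values summing to at most $3^{2t}$. Its roots have modulus at most $3^{2t}$, which bounds the trace.

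Suppose (3) holds. Let $\Omega$ act on $P=\QQ[u^{\pm1}]$, with $u$ acting by multiplication. In the dihedral case, let a chosen reflection $s$ act by $u\mapsto u^{-1}$. For an integer $n$, put $P_n=P/(u+u^{-1}-n)$, and identify $P_n$ with $\QQ^2$ using the basis $1,u$. Elements of $\Omega$ act on $P_n$ by integer matrices that depend polynomially on $n$.

The module $\Lambda\otimes\QQ$ is isomorphic to $P_{n_0}$: send $1$ to a nonzero vector, fixed by $s$ in the dihedral case. The quotient of $\mathcal A\otimes\QQ$ by its torsion submodule is free over $\QQ[u^{\pm1}]$. So (3) allows us to lift $\phi_{n_0}$ to a $u$--equivariant map $\phi\colon\mathcal A\to P$. Averaging over $s$ makes $\phi$ equivariant under $\Omega$. Let $\phi_n\colon\mathcal A\to P_n=\QQ^2$ be its specializations.

Let $\Lambda_{(2)}\subset\QQ^2$ be the localization of $\Lambda$ at the prime $2$. Suppose $n-n_0$ is divisible by a sufficiently high power of $2$. Then the generators of $\Omega$, acting on $P_n$, preserve $\Lambda_{(2)}$ and act modulo $2\Lambda_{(2)}$ as they do for $n_0$. Also, $\phi_n$ and $\phi_{n_0}$ agree modulo $2\Lambda_{(2)}$ on a finite set of generators of $\mathcal A$. It follows that
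\begin{equation}\label{congruence}
\phi_n\equiv\phi_{n_0}\pmod{2\Lambda_{(2)}}\quad\text{on all of }\mathcal A.
\end{equation}

Take such an $n$ with $|n|\geq3$. The image of $\phi_n$ is nonzero, finitely generated and $u$--invariant. Since $u$ acts irreducibly on $\QQ^2$, the image is a lattice. Dividing $G$ by the kernel of $G_1\to P_n$ gives an extension $G_n$ of $\Omega$ by $\ZZ^2$, in which $u$ has trace $n$. If $\Omega=\ZZ$, this is the group of a $\Sol$ torus bundle.

In the dihedral case, let $g\in G$ map to a reflection. Then $\rho(g)^2$ is not the square of any $v\in\Lambda$. Otherwise $\rho(g)$ would commute with $v$, and $v^{-1}\rho(g)$ would have order two. By \eqref{congruence}, $\phi_n(g^2)\neq0$. Hence $G_n$ is torsion-free. Reflections act with determinant $-1$, so $G_n$ is an amalgam of two Klein bottle groups along their orientation subgroups. It is therefore the group of a $\Sol$ manifold.

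Infinitely many traces $n$ occur, so $G$ is not tiny.
\end{proof}

\section{Tiny groups}\label{Sec-tiny}

In this section, we show that one flexible epimorphism gives infinitely many quotients, and then complete the proofs.

\subsection{Consequences of flexibility}

\begin{lemma}\label{boundary}
Let $Y$ be a compact aspherical $3$--manifold with nonempty boundary. If $\pi_1Y$ contains two elements whose squares do not commute, then $\pi_1Y$ is not tiny.
\end{lemma}

The hypothesis excludes only the ball, the solid torus and the two interval bundles mentioned in Section \ref{Sec-background}.

\begin{proof}
We have $\chi(Y)\leq0$. If $\chi(Y)=0$, the boundary is toral, and Lemma \ref{fillings} gives infinitely many closed aspherical fillings.

If $\chi(Y)<0$, choose an epimorphism $\pi_1Y\to\ZZ=\langle u\rangle$. The rational first homology of the corresponding cover has rank at least $-\chi(Y)$ over $\QQ[u^{\pm1}]$. So it admits a nonzero homomorphism to $\QQ[u^{\pm1}]$, which remains nonzero in $P_n$ for some $n\geq3$. As in the proof of Proposition \ref{sol}, this gives an epimorphism onto the group of a $\Sol$ torus bundle. It satisfies condition (3) by construction, so Proposition \ref{sol} applies.
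\end{proof}

\begin{proposition}\label{flexibleInfinite}
Let $G$ be finitely generated. If there is a flexible epimorphism $\rho\colon G\to\pi_1N$, with $N$ closed, aspherical and not Euclidean, then $G$ is not tiny.
\end{proposition}

\begin{proof}
Let $\hat\rho\colon G\to\pi_1\hat N$ be a lift. In type (i), we are free to choose the product fibration of $W$. If $\partial X$ belongs to a Seifert piece of $X$, we choose it so that its fiber differs from the fiber of that piece.

We first claim that $N(j)$ is aspherical for large $|j|$, and that no closed manifold covers $N(j)$ for infinitely many $j$.

In type (i), $X$ is irreducible and Lemma \ref{fillings} applies. So $N(j)$ is aspherical for large $|j|$, and it has a geodesic of length tending to zero or a singular fiber of order tending to infinity. In types (ii) and (iii), Lemma \ref{twists} shows that $N(j)$ is non-geometric for large $|j|$, and that some $\Delta(S)$ or $|e(J)|$ tends to infinity. In all cases, each homeomorphism type occurs for finitely many $j$.

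If these manifolds are not Seifert fibered, the claim follows from Corollary \ref{main-degree}. If they are, then $W$ has type (i), and their base orbifolds are hyperbolic with unbounded cone orders. The base orbifold of a fixed common cover would cover these orbifolds with bounded degree, by comparison of areas. This would bound their cone orders. The claim follows.

The subgroup of $\pi_1N$ generated by all squares has finite index, so it is not abelian. By residual finiteness, $\pi_1N$ has a finite quotient $Q$ containing two elements whose squares do not commute. For large multiples $k$ of $|Q|$, put
$$H_k=p_{k*}\hat\rho(G)\leq\pi_1N(mk).$$
By Lemma \ref{surgeryMaps}, $H_k$ maps onto $Q$.

Suppose some $H_k$ has infinite index. By the compact core theorem \cite{Sc}, it is the group of a compact aspherical manifold with nonempty boundary. Then $G$ is not tiny, by Lemma \ref{boundary}. Otherwise each $H_k$ is the group of a closed aspherical manifold covering $N(mk)$. By the claim, these groups fall into infinitely many isomorphism classes.
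\end{proof}

\subsection{Summary of proofs}

\begin{proof}[Proof of Theorem \ref{main-tiny}]
Each of the three conditions implies that $G$ is not tiny, by Propositions \ref{flexibleInfinite}, \ref{seifert} and \ref{sol}.

Conversely, suppose that none of them holds for any epimorphism. There are finitely many Euclidean targets, and all epimorphisms onto other targets are rigid. By Theorem \ref{main-rigid}, only finitely many targets are neither Seifert fibered nor $\Sol$--geometric. The Seifert fibered targets have finitely many bases by Corollary \ref{bases}, and bounded Euler numbers by Proposition \ref{seifert}. So there are finitely many of them. The $\Sol$ targets have bounded trace by Proposition \ref{sol}, so they too are finite in number.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-dihedral}]
For a character $w\colon G\to\{\pm1\}$, a nonzero class in $H^1(G;\QQ^w)$ gives an action on the line with infinite cyclic or infinite dihedral image. Hence the hypothesis implies that every subgroup of index at most two has $b_1=0$. Finitely many relations of $G$ suffice to determine $H_1(G;\ZZ/2)$ and the abelianizations of these subgroups. So we may replace $G$ by a finitely presented group that maps onto it and has the same property.

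Conditions (2) and (3) of Theorem \ref{main-tiny} each give a subgroup of index at most two with $b_1>0$. Condition (1) is excluded by Proposition \ref{bettiRigid}. Thus $G$ is tiny.

A spherical $3$--manifold group has either an abelian subgroup of index at most two or a commutator subgroup of order at most $120$. In both cases, if it is a quotient of $G$, its order is bounded in terms of $G$.

Finally, a compact $3$--manifold whose group is a quotient of $G$ has $b_1=0$. So its boundary consists of spheres, which we cap off. By Grushko's theorem, it has a bounded number of nontrivial prime summands. Each is aspherical or spherical, and its group is a quotient of $G$. This leaves finitely many groups.
\end{proof}

\begin{example}\label{examples}
The following finitely presented groups have $b_1=0$ and are not tiny.
\begin{enumerate}
\item Let $N$ be a $\Nil$ manifold fibered over the projective plane with two cone points of order two. Then $b_1(N)=0$ and $w$ is nontrivial. The group $G=\ZZ\rtimes_w\pi_1N$ is virtually nilpotent and has $b_1=0$. The first coordinate is a $w$--twisted cocycle that is nonzero on the kernel of $G\to\pi_1N$. So condition (2) holds.
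\item For the same $N$, let $G=\pi_1(N\#N)$, and let $\rho$ be the identity on both free factors. The Mayer--Vietoris sequence gives
$$\dim H^1(G;\QQ^w)=2\dim H^1(N;\QQ^w)+1.$$
So the group of a rational homology sphere need not be tiny.
\item Let $N$ be the union of a hyperbolic knot exterior and a twisted interval bundle $W$ over the Klein bottle, glued so that $b_1(N)=0$. Fiber $W$ over the M\"obius band, and let $G=\pi_1\hat N$ with $m=1$. The circle fiber of $E$ is conjugate to its inverse, so $b_1(G)=0$. By Lemmas \ref{surgeryMaps} and \ref{twists}, $G$ maps onto the groups of infinitely many non-geometric manifolds.
\end{enumerate}
\end{example}

\section{Conclusion}\label{Sec-conclusion}

Theorem \ref{main-tiny} is a structural criterion. It does not provide an algorithm, since it quantifies over all epimorphisms.

\begin{question}
Can one decide from a finite presentation whether a group is tiny?
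\end{question}

When a group is not tiny, it may still have few quotients in a given class. Agol and Liu \cite{AL} proved this for groups with $b_1=1$ and knots in the $3$--sphere.

\begin{question}
Does a finitely generated group with $b_1=1$ map onto only finitely many groups of knots in integral homology spheres?
\end{question}

Our results concern orientable manifolds. Lemma \ref{surgeryMaps} uses only local circle actions, which suggests the following.

\begin{question}
What is the analogue of Theorem \ref{main-tiny} for nonorientable $3$--manifolds and for $3$--orbifolds?
\end{question}

\end{document}
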